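\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\GL{\operatorname{GL}}
\newcommand\sq{\operatorname{sq}}
\newcommand\vol{\operatorname{vol}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\E{\mathbb{E}}
\def\LL{\mathcal{L}}
\def\TT{\mathcal{T}}
\def\NN{\mathcal{N}}
\def\CC{\mathcal{C}}
\def\PP{\mathcal{P}}
\def\BB{\mathfrak{B}}
\def\eps{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title{Quadratic forms in 5 prime variables}
\author{Claude}
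\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local-global principle for prime solutions to $Q(x_1,\dots,x_n)=N$, where $Q$ is a nonsingular integral quadratic form and $n\geq5$. For $n\geq6$ there is no other condition on $Q$. For $n=5$ we exclude only the forms $x_iL_1+x_jL_2+cL_3^2$, none of which is definite. We find $X^{n-2-o(1)}$ solutions of size $X$, but not an asymptotic. The principle is false for $n=4$.

We work inside a sublattice on which many commuting rational rotations of the quadric are integral. Averaging over these rotations, and then over a large family of reflections, reduces the problem to the Gowers uniformity of the primes.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $Q$ be a nonsingular quadratic form in $n$ variables with integer coefficients. Our subject is the equation $Q(x_1,\dots,x_n)=N$ in primes.

Call an integer $N$ \emph{admissible} if the equation is soluble in $(\Z_p^{\times})^n$ for every prime $p$. If this fails at $p$, then $p$ is a coordinate of every prime solution. Call $Q$ \emph{exceptional} if $n=5$ and
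\begin{equation}\label{exceptional} Q=x_iL_1+x_jL_2+cL_3^2\end{equation}
for some $i\neq j$, some rational linear forms $L_1,L_2,L_3$ and some $c\in\Q$. Equivalently, setting some two of the five variables to zero leaves a form of rank one.

\begin{theorem}\label{main}
Suppose that $n\geq5$ and that $Q$ is not exceptional. Let $\Omega\subset(0,1)^n$ be open, let $J\subset Q(\Omega)$ be compact, and let $X$ be sufficiently large in terms of $Q$, $\Omega$ and $J$. Then for every admissible $N$ with $N/X^2\in J$, the equation $Q(x)=N$ has at least
\[ X^{n-2}\exp\big(-(\log\log X)^5\big)\]
solutions $x\in X\Omega$ in which every coordinate is prime.
\end{theorem}

The exponent $n-2$ is the correct one, since there are only $O(X^{n-2})$ integer solutions in $X\Omega$. An exceptional form has signature $(3,2)$ or $(2,3)$, and such forms lie in a subvariety of codimension three in the space of quinary forms. Taking $J$ to be a point, or a short interval about $0$, gives the following.

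\begin{corollary}
Let $n\geq5$. If $Q$ is positive definite, then every sufficiently large admissible integer is $Q(p_1,\dots,p_n)$ for some primes $p_i$. If $Q$ is not exceptional and has a zero with positive real coordinates, then every admissible integer has infinitely many such representations.
\end{corollary}

The number $5$ in Theorem \ref{main} cannot be lowered. The nonsingular form
\[ x_1x_2-x_4(x_1+x_2+x_3)\]
vanishes at $(1,1,-1,1)$, so $0$ is admissible, and it also vanishes at the positive point $(3,3,3,1)$. However, at a prime zero $x_4$ would equal $x_1$ or $x_2$, and the other of these would equal $x_1+x_2+x_3$.\medskip

\emph{Previous results.} Hua \cite{hua} treated five squares of primes, and his method applies to diagonal forms. For non-diagonal forms, Liu \cite{liu} obtained an asymptotic for a wide class in 10 variables, Zhao \cite{zhao} for all forms of rank at least 9, and Green \cite{green} for generic forms in 8 variables. Forms of small off-diagonal rank were handled by Dobrowolski \cite{dobrowolski} and Kowalska \cite{kowalska}. Very recently Pei \cite{pei} proved an asymptotic for a Zariski-open set of forms in 7 variables. All of these papers use the circle method. As far as solubility is concerned, Theorem \ref{main} reduces the number of variables to five, and from six variables on it needs no genericity.

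Our argument is different, and borrows from several sources. Moving between integer points of a quadric by rational rotations goes back to Linnik \cite{linnik}. Inserting an almost constant sum of divisibility conditions before applying Cauchy--Schwarz is the device of Daboussi and K\'atai \cite{katai}. Frantzikinakis and Host \cite{fh} and Green and Sawhney \cite{gs} brought Gowers norms to bear on quadratic problems. The one deep fact about primes that we use is a quasipolynomial Gowers uniformity estimate. It is due to Leng \cite{leng}, rests on the inverse theorem of Leng, Sah and Sawhney \cite{lss}, and is quoted in the form given by Matthiesen, Ter\"av\"ainen and Wang \cite{mtw}.\medskip

\emph{What remains open.} We count only the solutions in certain sublattices of index $X^{o(1)}$, and so we do not obtain the asymptotic formula that is expected for all $n\geq5$. Where the papers above apply, their conclusions are more precise than ours. We also expect Theorem \ref{main} to hold for the forms \eqref{exceptional}. For some of them, however, the sublattices we would need force a coordinate to be composite.\medskip

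\emph{Notation.} Put $B(x,y):=Q(x+y)-Q(x)-Q(y)$. Orthogonality refers to $B$ unless we say otherwise, and $\langle\cdots\rangle$ denotes linear span. Let $e_1,\dots,e_n$ be the standard basis of $\Q^n$ and let $\lambda_1,\dots,\lambda_n$ be the dual basis, so that $B(\lambda_i,x)=x_i$. If $Q(v)\neq0$, the reflection in $v$ is
\[ s_v(x):=x-\frac{B(x,v)}{Q(v)}v.\]
We write $V:=\{x\in\Z^n:Q(x)=N\}$ and $|x|:=\max_i|x_i|$. A \emph{plane} is a two-dimensional subspace of $\Q^n$. A vector has \emph{height} at most $H$ if the numerators and denominators of its coordinates are bounded by $H$. A plane has height at most $H$ if it is spanned by two such vectors.

We set
\[ \LL:=\log\log X,\qquad H_A:=\exp(\LL^A).\]
Here $A\geq1$ is always independent of $X$, so $H_{A+1}$ exceeds any fixed power of $H_A$ and $H_A=X^{o(1)}$. Throughout, $X$ is large in terms of all fixed parameters and $N$ is as in Theorem \ref{main}. Implied constants may depend on $Q,\Omega,J$ and $A$.

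Functions on $\Z$ are extended by zero to $\Q$. We write $\theta_z$ for the indicator function of the integers with no prime factor $\leq z$, $\tau$ for the divisor function, $[X]$ for $\Z\cap[1,X]$ and $\E$ for an average. The Gowers norms $\Vert\cdot\Vert_{U^k[X]}$ are as in \cite[Appendix B]{gt}.

\section{Outline of the argument}

For this sketch, let $n=5$ and let $Q$ have general coefficients. We wish to replace the five prime weights, one after another, by sieve-theoretic models. Each weight differs from its model by a function of very small Gowers norm. The hardest replacement is the first, where we must save a large power of $\log X$ in
\[ \sum_{x\in V}f_1(x_1)\cdots f_5(x_5),\]
knowing only that $f_1$ is uniform and that the other $f_i$ are bounded.

Section \ref{sec-free} deals with an easier kind of sum, in which all the linear forms that carry arbitrary functions vanish on some plane $\Pi$. Two variables are then free, and the projection of $V$ along $\Pi$ is almost a dense subset of $\Z^3$. We average over reflections in vectors of $\Pi^{\perp}$. An application of Cauchy--Schwarz then removes the quadratic equation altogether. What is left is a linear pattern, which is controlled by a Gowers norm.

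To reach this situation we use two families of rotations. A rotation $t_1$ of the plane $\Pi_1=\langle e_1,e_2\rangle$ does not change $x_3,x_4,x_5$. A rotation $t_2$ of the orthogonal plane $\Pi_2=\langle e_1,e_2,\lambda_2\rangle^{\perp}$ does not change $x_2$, and it commutes with $t_1$. After substituting $t_1t_2x$ for $x$, two applications of Cauchy--Schwarz eliminate $f_2,\dots,f_5$. Four copies of $f_1$ remain. Their arguments form a parallelogram, so they span only three dimensions and two variables are free.

The difficulty is that, for a typical $x\in V$, too few of the points $t_1t_2x$ are integral. We therefore restrict $x$ to a lattice $\Gamma$, constructed in Section \ref{sec-rot}, which is mapped into $\Z^5$ by a large power of $\log X$ rotations of each kind. The index of $\Gamma$ exceeds every power of $\log X$, so the Cauchy--Schwarz steps must be carried out inside $\Gamma$. This is done in Section \ref{sec-replace}. The estimate of Section \ref{sec-free}, on the other hand, is strong enough to absorb the index.

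Section \ref{sec-planes} shows that suitable planes exist for every form that is not exceptional, apart from some split forms for which no planes are needed. Section \ref{sec-local} gives the lower bound for the model count.

\section{The main reduction}\label{sec-reduction}

Here we state four propositions and deduce Theorem \ref{main} from them.

Since $\nabla Q$ does not vanish on $\Omega$, a compactness argument lets us assume that $J$ is contained in the image under $Q$ of the interior of a closed box $\BB\subset\Omega$. Fix smooth functions $\phi_i:\R\to[0,1]$ such that $\prod_i\phi_i(x_i)$ equals $1$ on $\BB$ and is compactly supported in $\Omega$.

\begin{definition}
We call $\lambda_j$ \emph{null} if $Q(\lambda_j)=0$. A plane is \emph{good} if $Q$ does not vanish identically on it and it contains no null $\lambda_j$.
\end{definition}

\begin{proposition}[Planes]\label{planes}
If $Q$ is not exceptional then, after relabelling the variables, one of the following holds.
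\begin{itemize}
\item[(I)] $Q=Q_1(x_1,\dots,x_{n-2})+Q_2(x_{n-1},x_n)$.
\item[(II)] $\Pi_1:=\langle e_1,e_2\rangle$ is good, and $Z:=\langle e_1,e_2,\lambda_1,\lambda_2\rangle$ has dimension at most $n-2$.
\item[(III)] $n=5$, both $\Pi_1:=\langle e_1,e_2\rangle$ and $\Pi_2:=\langle e_1,e_2,\lambda_2\rangle^{\perp}$ are good planes, and $\lambda_1\notin\Pi_2^{\perp}$.
\end{itemize}
\end{proposition}

Fix such a labelling and one case that holds. This gives us zero, one or two planes $\Pi_i$. Put $K:=\lceil10(n+3)\LL\rceil$.

\begin{proposition}[Rotations]\label{rotations}
Let $\PP$ be a set of at most $n$ primes. There are a positive integer $m=\exp(o(\LL^5))$, a lattice $\Gamma\leq\Z^n$ and, for each $\Pi_i$, a set $\TT_i\ni1$ of $2^K$ rational isometries of $Q$ with the following properties. We put $\TT_i=\{1\}$ if $\Pi_i$ is absent, and $\TT:=\TT_1\TT_2$.
\begin{enumerate}
\item Each $t\in\TT_i$ fixes $\Pi_i^{\perp}$ pointwise, and $t^{\pm1}-1$ has image in $\Pi_i$. The elements of $\TT_1\cup\TT_2$ commute. For $t\in\TT$, the entries of $t^{\pm1}$ are $O(1)$ and lie in $m^{-1}\Z$.
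\item If $\lambda_j\notin\Pi_i^{\perp}$, then any line through $0$ contains $t^{-1}\lambda_j$ for at most three $t\in\TT_i$.
\item The prime factors of $m$ exceed $K$ and lie outside $\PP$. For each $t\in\TT$ we have
\[ t\Gamma=\{x\in\Z^n:m\mid B(x,v)\}\]
for some $v\in\Z^n$ with $m\mid Q(v)$. Modulo each prime $p\mid m$, the vector $v$ is nonzero and no $\lambda_j$ is a multiple of it.
\end{enumerate}
\end{proposition}

All constants are uniform in $\PP$, which is there only to deal with Siegel zeros.

\begin{proposition}[Solutions in the lattices]\label{local}
There is $p_0=p_0(Q)$ such that the following hold for every $t\in\TT$.
\begin{enumerate}
\item For fixed $C$, the number of $x\in V\cap t\Gamma$ with $|x|\leq CX$ is $O_C(X^{n-2}m^{-1}\log X)$.
\item Let $z=H_A$ with $A\geq5$. For each $i$, let $\chi_i$ be either zero or a real primitive character whose conductor is at most $z$ and is divisible by a prime $p_i\in\PP$ with $p_i>p_0$. Then at least $X^{n-2}/(m\log X)$ points $x\in V\cap t\Gamma\cap X\BB$ satisfy $\theta_z(x_i)=1$ and $\chi_i(x_i)\leq0$ for all $i$.
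\end{enumerate}
\end{proposition}

For functions $f_1,\dots,f_n$ supported on $[X]$, define
\begin{equation}\label{N-def}
\NN(f_1,\dots,f_n):=\E_{t_1\in\TT_1,\,t_2\in\TT_2}\sum_{x\in V\cap\Gamma}\ \prod_{i=1}^nf_i\big((t_1t_2x)_i\big).
\end{equation}
The inner sum is also the sum of $\prod_if_i(y_i)$ over $y\in V\cap t_1t_2\Gamma$.

Call $f:\Z\to\C$ \emph{$A$-structured} if it is a convex combination of functions $w(x/X)\psi(x)\theta_z(x)$. Here $w$ and $\psi$ are $1$-bounded, $w$ is $H_A$-Lipschitz and supported on $[0,1]$, $\psi$ has period at most $H_A$, and $2\leq z\leq H_A$.

\begin{proposition}[Replacement]\label{replacement}
For every $A\geq5$ there is $A'=A'(Q,A)\geq A$ with the following property. Let $f_1,\dots,f_n$ be $1$-bounded and supported on $[X]$. Suppose that, for some $i$, the functions $f_1,\dots,f_{i-1}$ are $A$-structured and $\Vert f_i\Vert_{U^{2n-1}[X]}\leq1/H_{A'}$. Then
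\[ |\NN(f_1,\dots,f_n)|\leq X^{n-2}m^{-1}(\log X)^{-n-2}.\]
\end{proposition}

Finally we describe the models. Suppose that a primitive character of conductor at most $z$ has an $L$-function with a real zero in $[1-1/(1000\log z),1)$. By the Landau--Page theorem the character and the zero are unique and the character is real. Call them $\chi_z$ and $\beta_z$. If there is no such character, put $\chi_z=0$ and $\beta_z=1$. For $x\geq1$ define
\[ \widetilde\Lambda_z(x):=\prod_{p\leq z}\Big(1-\frac1p\Big)^{-1}\cdot\theta_z(x)\big(1-\chi_z(x)x^{\beta_z-1}\big)\geq0.\]
As usual, $\Lambda$ is the von Mangoldt function.

\begin{theorem}[{\cite[Proposition 4.6]{mtw}}]\label{uniformity}
For each $k$ there is $c_k>0$ such that
\[ \Vert\Lambda-\widetilde\Lambda_z\Vert_{U^k[X]}\ll_k\exp(-(\log z)^{c_k})\]
whenever $\exp(\LL^{1/c_k})\leq z\leq\exp((\log X)^{1/10})$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
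Put $A_0=5$, and successively choose $A_i\geq A_{i-1}$ such that $c_{2n-1}A_i\geq A'(Q,A_{i-1})+1$. Let $z_i:=H_{A_i}$ and
\[ P_i(x):=\phi_i(x/X)1_{x\text{ prime}}\log x,\qquad M_i(x):=\phi_i(x/X)\widetilde\Lambda_{z_i}(x).\]
Both functions take values in $[0,\log X]$, and $M_i/\log X$ is $A_i$-structured. The norm $U^{2n-1}$ is invariant under multiplication by linear phases, so Fourier inversion shows that the cutoff $\phi_i$ costs only a constant factor. Proper prime powers contribute $O(X^{-c})$ to this norm, for some $c>0$. Thus Theorem \ref{uniformity} gives
\[ \Vert P_i-M_i\Vert_{U^{2n-1}[X]}\leq1/H_{A'(Q,A_{i-1})}.\]

If $\chi_{z_i}\neq0$, let $p_i$ be the largest prime factor of its conductor, and let $\PP$ be the set of these primes. Since $L(1,\chi)\neq0$ for each fixed nonprincipal $\chi$, the conductors tend to infinity with $X$. They are squarefree apart from a factor of at most $8$, so $p_i>p_0$.

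Apply Proposition \ref{rotations} with this $\PP$. By Proposition \ref{local}(2), with $z=z_n$,
\[ \NN(M_1,\dots,M_n)\geq X^{n-2}/(m\log X).\]
By Proposition \ref{replacement}, applied after dividing each function by $\log X$,
\begin{align*}
\NN(P_1,\dots,P_n)-\NN(M_1,\dots,M_n)&=\sum_{i=1}^n\NN(M_1,\dots,M_{i-1},P_i-M_i,P_{i+1},\dots,P_n)\\
&\ll X^{n-2}/(m\log^2X).
\end{align*}
Now $\NN(P_1,\dots,P_n)$ is at most $\log^nX$ times the number of prime solutions in $X\Omega$. That number is therefore $\gg X^{n-2}m^{-1}(\log X)^{-n-1}$, which is enough because $m=\exp(o(\LL^5))$.
\end{proof}

\section{Choosing the planes}\label{sec-planes}

This section contains the proof of Proposition \ref{planes}. Write $a_{ij}:=B(e_i,e_j)$. We assume that no relabelling puts $Q$ in the form (I), and express this by saying that $Q$ does not split. Note that the $i$th coordinate of $\lambda_j$ is $B(\lambda_i,\lambda_j)$. In particular, a null $\lambda_j$ has $j$th coordinate zero.\medskip

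\emph{The case $n\geq6$.} Here $\dim Z\leq4\leq n-2$, so it suffices to find a good plane $\langle e_k,e_l\rangle$.

Call $l$ a \emph{leaf}, with \emph{parent} $j\neq l$, if $e_l$ is parallel to $\lambda_j$. This means that $a_{il}=0$ for all $i\neq j$. Distinct leaves have distinct parents. A parent is not a leaf, since otherwise $Q$ would split. So the set $S$ of non-leaves has at least three elements.

Suppose that no plane $\langle e_k,e_l\rangle$ with $k,l\in S$ is good. A null $\lambda_j$ in such a plane has support exactly $\{k,l\}$. Hence $j\notin\{k,l\}$, and $\lambda_j$ is orthogonal to the plane. So each of these planes is degenerate, that is, $a_{kl}^2=a_{kk}a_{ll}$.

If $a_{kk}=0$ for some $k\in S$, then $a_{kl}\neq0$ only when $l$ is the leaf with parent $k$, and $Q$ splits. So all the $a_{kk}$ with $k\in S$ are nonzero. It follows that each of our planes has a one-dimensional radical, spanned by some $\lambda_{j(k,l)}$ with support $\{k,l\}$.

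Take distinct $h,k,l\in S$. The three corresponding vectors $\lambda_j$ are distinct, hence independent. The Gram matrix of $e_h,e_k,e_l$ cannot have rank one, as its kernel would contain all three of them. It cannot have rank two, as its principal $2\times2$ minors vanish. So it is nonsingular, which forces $B(\lambda_{j(k,l)},e_h)\neq0$ and hence $j(k,l)=h$. Therefore $S=\{h,k,l\}$, and $\langle e_h,e_k,e_l\rangle=\langle\lambda_h,\lambda_k,\lambda_l\rangle$ is orthogonal to every other $e_i$. This is impossible, because there is a leaf and it is not orthogonal to its parent.\medskip

\emph{The case $n=5$.} Let $I$ be the set of $j$ for which $\lambda_j$ is null. If $i,j\in I$ are distinct then $B(\lambda_i,\lambda_j)\neq0$. Otherwise both vectors would lie in the radical of the restriction of $Q$ to $\{x_i=x_j=0\}$, and $Q$ would be exceptional. So for $j\in I$ the support of $\lambda_j$ contains $I\setminus\{j\}$ and omits $j$.

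We claim that there are $k\neq l$ such that
\begin{itemize}
\item[(a)] $(a_{kl},a_{ll})\neq(0,0)$;
\item[(b)] $\langle e_k,e_l\rangle$ contains no null $\lambda_j$;
\item[(c)] no null $\lambda_j$ with $j\neq k$ is orthogonal to $\lambda_k$.
\end{itemize}
If $I$ is empty this is clear. Otherwise (c) holds for every $k\in I$. For such $k$ the vector $e_k$ is not parallel to $\lambda_k$, so $a_{kl}\neq0$ for some $l\neq k$. Suppose, for a contradiction, that (b) fails whenever $k\in I$ and (a) holds.

If $|I|\geq4$, every null $\lambda_j$ has at least three nonzero coordinates, so (b) cannot fail.

If $|I|=3$, there are $k\in I$ and $l\notin I$ with $a_{kl}\neq0$, since $Q$ does not split. Every null $\lambda_j$ has two nonzero coordinates in $I$, so (b) holds for this pair.

If $I=\{1\}$, then $\lambda_1$ is parallel to $e_l$ whenever $l\neq1$ and $a_{1l}\neq0$. So there is exactly one such $l$, and the variables $x_1,x_l$ split off.

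If $I=\{1,2\}$ then, as $Q$ does not split, we may assume that $a_{13}\neq0$. The failure of (b) for $(1,3)$ gives $\lambda_2=\alpha e_1+\beta e_3$ with $\alpha\neq0$, and $B(\lambda_2,e_3)=0$ gives $\beta\neq0$. For $l=4,5$ the pair $(1,l)$ now satisfies (b), so $a_{1l}=a_{ll}=0$. Then $B(\lambda_2,e_l)=0$ gives $a_{3l}=0$. If $a_{24}$ were zero, $e_4$ would be parallel to $\lambda_5$ and we would have $5\in I$. So $a_{24}\neq0$, and similarly $a_{25}\neq0$. The failure of (b) for $(2,4)$ and $(2,5)$ shows that $\lambda_1$ is parallel to $e_2$. This contradicts $a_{24}\neq0$, and the claim follows.

Relabel so that $(k,l)=(2,1)$. By (a) and (b), $\Pi_1$ is good. If $\dim Z\leq3$ we have (II). Otherwise $\Pi_2$ is a plane and $\lambda_1\notin\Pi_2^{\perp}$. A null $\lambda_j$ in $\Pi_2$ would have $j\neq1,2$ and would contradict (c). Finally, suppose that $Q$ vanished on $\Pi_2$. Then $\Pi_1$ and $\Pi_2$ would both lie in the three-dimensional space $\Pi_2^{\perp}$, so they would share a nonzero vector. This vector would be orthogonal to $\lambda_2$, hence parallel to $e_1$. It would also be orthogonal to $\Pi_1$, contrary to (a). So (III) holds.\qed

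\section{Commuting rational rotations}\label{sec-rot}

All the rotations in this paper are products of two reflections. The following lemma records where they are integral.

\begin{lemma}\label{rot-lemma}
Let $v_0,u\in\Z^n$ be orthogonal, with $Q(v_0)\neq0$. Let $D>1$ be a multiple of $Q(v_0)^2$ and let $a\equiv1\pmod D$. Put $v=av_0+Du$ and $v^*=av_0-Du$. Then $q_v:=Q(v)/Q(v_0)$ is an integer congruent to $1$ modulo $D$, and $q_{v^*}=q_v$. Moreover, with
\[ t_v:=s_{v_0}s_v,\qquad\Gamma_v:=\{x\in\Z^n:q_v\mid B(x,v)\},\]
the following hold.
\begin{enumerate}
\item $t_v\in\GL_n(\Z_p)$ for every $p\nmid q_v$.
\item $t_v\Gamma_v=\Gamma_{v^*}$, and $t_vx\equiv x\pmod{D/Q(v_0)^2}$ for $x\in\Gamma_v$.
\item If $v$ is nonzero modulo each $p\mid q_v$, then $\Gamma_v=\Z^n\cap t_v^{-1}\Z^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $q_v=a^2+D^2Q(u)/Q(v_0)$, which gives the first assertions. The rest may be checked one prime at a time.

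If $p\nmid q_vD$, both reflections are $p$-integral. If $p\mid D$, then $v\equiv v_0$ and $q_v\equiv1$ modulo $D$, so the entries of $s_v-s_{v_0}$ lie in $(D/Q(v_0))\Z_p$. Hence those of $t_v-1=s_{v_0}(s_v-s_{v_0})$ lie in $(D/Q(v_0)^2)\Z_p$. Also $\det t_v=1$.

If $p\mid q_v$, then $s_v$ preserves $\Gamma_v\otimes\Z_p$. The map $s_{v_0}$ lies in $\GL_n(\Z_p)$, and it carries this lattice to $\Gamma_{v^*}\otimes\Z_p$ because $s_{v_0}v=-v^*$. Finally, if $v$ is nonzero modulo $p$ and $x\in\Z_p^n$, then $s_vx\in\Z_p^n$ only when $q_v\mid B(x,v)$ in $\Z_p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rotations}]
In case (I) take $m=1$ and $\Gamma=\Z^n$. Otherwise let $\Pi$ be one of the good planes $\Pi_i$. Fix an orthogonal basis $v_0,u\in\Z^n$ of $\Pi$, scaled so that $|Q(v_0)|>4|Q(u)|$.

The maps $s_{v_0}s_v$, with $v\in\Pi$ and $Q(v)\neq0$, form an abelian group. Indeed, in the Clifford algebra of $Q$ they are the conjugations by the invertible elements $v_0v$ of $v_0\Pi=\langle1,v_0u\rangle$, and this is a commutative algebra since $(v_0u)^2$ is a scalar. The groups attached to $\Pi_1$ and $\Pi_2$ commute with each other, because reflections in orthogonal vectors commute.

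Let $C$ be large in terms of $Q$, and let $D$ be a positive multiple of $(CK^2)!$. For $K<j\leq3K$ put
\[ v_j:=(1+Dj)v_0+Du,\qquad q_j:=q_{v_j}=(1+Dj)^2+D^2Q(u)/Q(v_0)>1.\]
All prime factors of $q_j$ exceed $CK^2$. We claim that the $q_j$ are pairwise coprime. If $p$ divides $q_j$ and $q_{j'}$, where $j\neq j'$, then it divides $D(j-j')(2+D(j+j'))$, and hence the last factor. So $2(1+Dj)\equiv D(j-j')\pmod p$, and $p$ divides $Q(v_0)(j-j')^2+4Q(u)$. But this is a nonzero integer of size at most $CK^2$. The claim follows, and so we may select $K$ of the $v_j$ for which $q_j$ has no prime factor in $\PP$.

For $\Pi_1$ take $D=(CK^2)!$, and let $m_1$ be the product of the selected $q_j$. For $\Pi_2$, if it is present, take $D=(CK^2)!\,m_1$. Then all the selected $q_v$ are pairwise coprime. Let $m$ be their product, so that $\log m\ll K^4\log K$. Let $\Gamma$ be the intersection of the selected $\Gamma_v$. Let $\TT_i$ consist of the $2^K$ products of subsets of the selected $t_v$ with $v\in\Pi_i$.

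We check (3) first. A prime $p\mid q_v$ is large and does not divide $D$, so $v$ is nonzero modulo $p$. By Lemma \ref{rot-lemma}(3),
\[ \Gamma\otimes\Z_p=\Z_p^n\cap t_v^{-1}\Z_p^n.\]
The other selected rotations lie in $\GL_n(\Z_p)$ and commute with $t_v$, so they preserve this lattice. Hence, for $t\in\TT$, the lattice $t\Gamma$ is obtained from $\bigcap_v\Gamma_v$ by replacing $v$ with $v^*$ for each factor $t_v$ of $t$. The Chinese remainder theorem combines these conditions into one congruence modulo $m$.

If $\lambda_j\notin\Pi$, then $\lambda_j,v_0,u$ are independent modulo $p$. If $\lambda_j\in\Pi$, then $Q(\lambda_j)\neq0$ since $\Pi$ is good, so $Q(\lambda_j)$ is a $p$-adic unit, whereas $p\mid Q(v)$. In neither case is $\lambda_j$ a multiple of $v$ or $v^*$ modulo $p$. This proves (3). Note also that $t$ fails to be $p$-integral exactly when $t_v$ is one of its factors, so the $2^K$ products are distinct.

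The direction of $v_j$ is within $O(1/K)$ of that of $v_0$. Thus $t_v^{\pm1}=1+O(1/K)$, and a product of at most $2K$ such matrices is bounded. The rest of (1) is clear from the formula for a reflection and Lemma \ref{rot-lemma}(1).

For (2), each $t\in\TT_i$ is $s_{v_0}s_v$ for some $v\in\Pi=\Pi_i$, and different $t$ give different directions $v$. We have $t^{-1}\lambda_j=s_v\lambda$, where $\lambda:=s_{v_0}\lambda_j\notin\Pi^{\perp}$. Only one direction $v$ has $B(\lambda,v)=0$. For the others, $s_v\lambda-\lambda$ is a nonzero multiple of $v$, so $s_v\lambda$ determines the direction. If $\lambda\notin\Pi$, then $s_v\lambda$ lies in $\lambda+\Pi$, which meets a line through $0$ at most once. If $\lambda\in\Pi$, then $Q(s_v\lambda)=Q(\lambda_j)\neq0$, which allows at most two points on such a line.
\end{proof}

\section{Sums with two free variables}\label{sec-free}

We now prove the analytic estimate on which everything rests. Write $H=H_A$. A \emph{weight of complexity $A$} is a function on $\Z^n$ of the form
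\begin{equation}\label{weight}
\omega(x)=w(x/X)\psi(x)\prod_{j=1}^r\theta_{z_j}(B(\eta_j,x)),\qquad0\leq r\leq n.
\end{equation}
Here $w$ and $\psi$ are $1$-bounded, $w$ is $H$-Lipschitz and supported on $[-H,H]^n$, and $\psi$ is periodic modulo an integer at most $H$. Also $2\leq z_j\leq H$, and the $\eta_j$ are nonzero vectors of height at most $H$.

\begin{proposition}\label{free}
For every $A\geq1$ there is $A'=A'(Q,A)$ with the following property. Let $\Pi$ be a plane and let $\mu_1,\dots,\mu_k\in\Pi^{\perp}$ be nonzero vectors, where $k\leq n$, all of height at most $H_A$. Suppose that $\mu_1\notin\Pi$ and that $\mu_1$ is not parallel to any other $\mu_i$. Let $\omega$ be a weight of complexity $A$, and let $F:\Q^n\to\C$ be $1$-bounded and invariant under translation by $\Pi^{\perp}$. Let $g_1,\dots,g_k$ be $1$-bounded and supported on $[X]$, with $\Vert g_1\Vert_{U^{2n-1}[X]}\leq1/H_{A'}$. Then
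\[ \Big|\sum_{x\in V}\omega(x)F(x)\prod_{i=1}^kg_i(B(\mu_i,x))\Big|\leq X^{n-2}/H_A.\]
\end{proposition}

We need two lemmas, whose proofs are in the appendices. Suppose that $\log X\leq H\leq\exp(\sqrt{\log X})$ and that $\Pi$ has height at most $H$. Choose a surjective homomorphism $\pi:\Z^n\to\Z^{n-2}$ with kernel $\Pi\cap\Z^n$, such that $\pi$ and a right inverse of it have entries $H^{O(1)}$. Choose $Y$ with $X\leq Y\leq H^{O(1)}X$ such that the cube $\CC:=\Z^{n-2}\cap[-Y,Y]^{n-2}$ contains $\pi(x)$ whenever $|x|\leq2HX$. We regard functions of $\pi(x)$ as functions on $\Z^{n-2}$.

\begin{lemma}\label{fibres}
If $\Theta(x)$ depends only on $\pi(x)$ and $|\Theta|\leq X^{1/4}$, then
\[ \sum_{x\in V,\ |x|\leq2HX}|\Theta(x)|\ll H^{O(1)}X^{n-2}\Big(\big(\E_{\CC}|\Theta|^2\big)^{1/2}+X^{-1/2}\Big).\]
\end{lemma}

\begin{lemma}\label{neumann}
Let $2\leq R\leq\exp(\sqrt{\log X})$ and $X^{-1/2}\leq\eps\leq1$. Let $\ell_1,\dots,\ell_k$, where $2\leq k\leq2n$, be nonzero rational linear forms on $\Z^{n-2}$ of height at most $R$, with $\ell_1$ proportional to none of the others. Let $\Gamma'\leq\Z^{n-2}$ have index at most $R$. Suppose that the $g_i$ are $1$-bounded, that $g_1$ is supported on $[X]$ and that $\Vert g_1\Vert_{U^{2n-1}[X]}\leq\eps^{2n}$. Then
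\[ \E_{x\in\CC}1_{\Gamma'}(x)\prod_{i=1}^kg_i(\ell_i(x))\ll R^{O(1)}\eps.\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{free}]
Write $H=H_A$ and $\Phi(x)=\prod_ig_i(B(\mu_i,x))$, and let $S$ be the sum to be estimated. In Steps 1 to 4 we assume that $r=0$ in \eqref{weight}, and show that $A'=A+4$ will do.\medskip

\textbf{Step 1: a family of reflections.} Since $n-2>n/2$, the form $Q$ does not vanish on $\Pi^{\perp}$. Nor does $B(\mu_1,\cdot)$, because $\mu_1\notin\Pi$. As $\dim\Pi^{\perp}\geq3$, we can find independent integer vectors $v_0,u_1,u_2\in\Pi^{\perp}$ of height $H^{O(1)}$ such that
\[ Q(v_0)\neq0,\qquad B(\mu_1,v_0)\neq0,\qquad B(v_0,u_1)=B(v_0,u_2)=0.\]
Let $D\leq H^{O(1)}$ be a positive even integer divisible by $Q(v_0)^2$ times the period of $\psi$. We also require $D$ to be divisible by a nonzero $3\times3$ minor of the coefficient matrix of $B(\cdot,v_0)$, $B(\cdot,u_1)$, $B(\cdot,u_2)$.

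Put $T=H_{A+1}$, $y=H_{A+2}$ and $U=y^C$, where $C$ is a large absolute constant. Let $\mathcal V$ be the set of vectors
\[ v=a_0v_0+D(a_1u_1+a_2u_2)\]
for which $a=(a_0,a_1,a_2)\in\Z^3$ is primitive,
\[ a_0\equiv1\pmod D,\qquad TU<a_0\leq2TU,\qquad|a_1|,|a_2|\leq U,\]
and $q_v$ has no prime factor $\leq y$. We use the notation of Lemma \ref{rot-lemma}. Note that $0<q_v\ll T^2U^2$ and that $\mathcal V$ is invariant under $v\mapsto v^*$.

For fixed $a_1,a_2$, a prime not dividing $D$ excludes at most two classes of $a_0$, and a prime dividing $D$ excludes none. The fundamental lemma of the sieve \cite[Lemma 6.3]{ik} leaves $\gg TU/(D\log^2y)$ values of $a_0$. If such an $a$ is imprimitive, its entries have a common prime factor greater than $y$, and this accounts for only $O(TU^3/y^2)$ triples. Hence $|\mathcal V|\geq U^3$.\medskip

\textbf{Step 2: a variance estimate.} Define
\[ \nu(x):=\E_{v\in\mathcal V}\,q_v1_{\Gamma_v}(x).\]
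This depends only on $\pi(x)$, since $\mathcal V\subset\Pi^{\perp}$. Let $v,v'\in\mathcal V$ correspond to $a,a'$. By the choice of $D$, the three forms $B(x,v_0)$, $DB(x,u_1)$, $DB(x,u_2)$ are jointly equidistributed modulo $q_vq_{v'}$. Expanding in additive characters, we see that $q_v1_{\Gamma_v}$ has mean $1$. Likewise, the mean of $q_vq_{v'}1_{\Gamma_v\cap\Gamma_{v'}}$ is the order $d=d(v,v')$ of the intersection of the cyclic subgroups of $(\Q/\Z)^3$ generated by $a/q_v$ and by $a'/q_{v'}$.

This intersection is generated by $a/d$, and also by $a'/d$. So $d$ divides $q_v$ and the cross product $a\times a'$. In particular $d=1$ or $d>y$.

Fix $a$ and $d$. The integer vector $(a\times a')/d$ has size $O(W)$, where $W=TU^2/d$. It lies in the lattice of integer vectors perpendicular to $a$ in the Euclidean sense, which has rank two and covolume at least $U$. So there are $O(1+W+W^2/U)$ possibilities for it. Each determines $a'$ modulo $\Z a$, and hence determines $a'$, given the range of $a_0'$. Therefore
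\begin{equation}\label{gcd}
\E_{v'}(d(v,v')-1)\ll\frac1{U^3}\sum_{d\mid q_v,\ d>y}\Big(d+TU^2+\frac{T^2U^3}{d}\Big)\ll\frac{\tau(q_v)T^2}{y}\ll y^{-1/2}.
\end{equation}
Each function $q_vq_{v'}1_{\Gamma_v\cap\Gamma_{v'}}$ or $q_v1_{\Gamma_v}$ has size and period $X^{o(1)}$, so its average over $\CC$ is within $X^{-1/2}$ of its mean. Thus $\E_{\CC}|\nu-1|^2\ll y^{-1/2}$, and Lemma \ref{fibres} gives
\begin{equation}\label{variance}
\sum_{x\in V,\ |x|\leq2HX}|\nu(x)-1|\ll H^{O(1)}X^{n-2}y^{-1/4},\qquad\sum_{x\in V,\ |x|\leq2HX}\nu(x)\ll H^{O(1)}X^{n-2}.
\end{equation}

\textbf{Step 3: removing the quadric.} By \eqref{variance} we may insert $\nu(x)$ into $S$. Since $t_v$ maps $V\cap\Gamma_v$ bijectively to $V\cap\Gamma_{v^*}$, this gives
\[ S=\E_{v\in\mathcal V}\,q_v\sum_{x\in V\cap\Gamma_v}(\omega F\Phi)(t_vx)+O(H^{O(1)}X^{n-2}y^{-1/4}).\]
Now $F(t_vx)=F(x)$ because $t_vx-x\in\Pi^{\perp}$, and $\psi(t_vx)=\psi(x)$ by Lemma \ref{rot-lemma}(2). Also $t_v=1+O(H^{O(1)}/T)$. So $w(t_vx/X)-w(x/X)$ is $O(H^{O(1)}/T)$, and it vanishes unless $|x|\leq2HX$. Put
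\[ \Theta(x):=\E_{v\in\mathcal V}\,q_v1_{\Gamma_v}(x)\Phi(t_vx).\]
Using \eqref{variance} again, we obtain $S=\sum_{x\in V}\omega(x)F(x)\Theta(x)+O(H^{O(1)}X^{n-2}/T)$. Each $t_v$ fixes $\Pi$ pointwise, so $\Theta$ depends only on $\pi(x)$. By Lemma \ref{fibres},
\begin{equation}\label{removed}
S\ll H^{O(1)}X^{n-2}\Big(\big(\E_{\CC}|\Theta|^2\big)^{1/2}+T^{-1}\Big).
\end{equation}

\textbf{Step 4: the linear pattern.} Expanding the square,
\[ \E_{\CC}|\Theta|^2=\E_{v,v'}\,q_vq_{v'}\,\E_{\CC}\,1_{\Gamma_v\cap\Gamma_{v'}}(x)\prod_{i=1}^kg_i\big(B(t_v^{-1}\mu_i,x)\big)\overline{g_i\big(B(t_{v'}^{-1}\mu_i,x)\big)}.\]
Call $(v,v')$ bad if $t_v^{-1}\mu_1$ is parallel to some $t_{v'}^{-1}\mu_i$. We have $t_v^{-1}\mu_1=s_v\mu$, where $\mu=s_{v_0}\mu_1$, and
\[ B(\mu,v)=-a_0B(\mu_1,v_0)+O(H^{O(1)}U)\neq0.\]
So in a bad pair $v\in\langle\mu,t_{v'}^{-1}\mu_i\rangle$ for some $i$. Given $v'$, this leaves $O(TU^2)$ choices for $v$. By \eqref{gcd}, the bad pairs contribute
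\[ \ll\E_{v,v'}\,d(v,v')1_{(v,v')\text{ bad}}+X^{-1/2}\ll y^{-1/2}+T/U\ll y^{-1/2}.\]
To each remaining pair apply Lemma \ref{neumann} with $R=H_{A+3}$ and $\eps=H_{A+4}^{-1/2n}$. These pairs contribute $\ll R^{O(1)}\eps\leq y^{-1/2}$. Hence \eqref{removed} gives $S\ll H^{O(1)}X^{n-2}/T$, and so $|S|\leq X^{n-2}/H$.\medskip

\textbf{Step 5: the sieve conditions.} We now induct on $r$, for all $A$ at once. Let $z=z_r$, $\eta=\eta_r$ and $\sigma=\LL^{A+1}$, so that $z^{\sigma}\leq H_{2A+1}$. The fundamental lemma provides functions
\[ \theta^{\pm}(x)=\sum_{d\mid x,\ d\leq z^{\sigma}}\xi_d^{\pm},\qquad|\xi_d^{\pm}|\leq1,\]
such that $\theta^-\leq\theta_z\leq\theta^+$ and $\theta^+-\theta^-$ has average $O(e^{-\sigma})$ on every interval of length at least $X$. On such an interval the cube of $E:=\theta^+-\theta_z$ has average $(\log X)^{O(1)}$, since $E(x)$ is at most the number of $d\leq z^{\sigma}$ dividing $x$. By Cauchy--Schwarz, $E^2$ has average $\ll e^{-\sigma/2}(\log X)^{O(1)}$.

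Apply Lemma \ref{fibres} to $E(B(\eta,x))$, using a plane of height $H^{O(1)}$ orthogonal to $\eta$. It shows that replacing $\theta_z$ by $\theta^+$ changes $S$ by $O(H^{O(1)}X^{n-2}e^{-\sigma/4})$, which is at most $X^{n-2}/2H$.

After this replacement we have at most $H_{2A+1}$ sums, each containing a condition $B(\eta,x)\in d\Z$. This condition can be absorbed into $\psi$, giving a weight of complexity $2A+2$ with $r-1$ sieve factors. By induction, with $2A+2$ in place of $A$, each sum is at most $X^{n-2}/H_{2A+2}$. This completes the proof.
\end{proof}

\section{Replacing one variable at a time}\label{sec-replace}

We can now prove Proposition \ref{replacement}. We take $A'$ large enough for Proposition \ref{free} to apply with complexity $A+1$.

Fix a compactly supported Lipschitz function $w_0:\R^n\to[0,1]$ which equals $1$ on $t^{-1}[0,1]^n$ for all $t\in\TT$. Put $\omega_0(x):=w_0(x/X)1_{\Gamma}(x)$. Inserting $\omega_0$ into \eqref{N-def} changes nothing, and Proposition \ref{local}(1) gives
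\begin{equation}\label{mass} \sum_{x\in V}\omega_0(x)\ll\Delta:=X^{n-2}m^{-1}\log X.\end{equation}
We will show that $\NN:=\NN(f_1,\dots,f_n)\ll2^{-K/4}\Delta$. This suffices, by the choice of $K$.

Recall that $(tx)_j=B(t^{-1}\lambda_j,x)$. The product of $\omega_0$ with at most $n$ factors $f_j((tx)_j)$ or their conjugates, where $t\in\TT$ and $f_j$ is $A$-structured, is a convex combination of weights of complexity $A+1$. All vectors and planes below may be taken to have height $O(m^{O(1)})\leq H_5$. So each application of Proposition \ref{free} gives a bound $X^{n-2}/H_6\leq2^{-K}\Delta$. We take $F=1$ unless another choice is stated.\medskip

\emph{Case} (I). Here $\langle e_{n-1},e_n\rangle=\langle\lambda_{n-1},\lambda_n\rangle$. If $i\leq n-2$, apply Proposition \ref{free} with this plane, with the vectors $\lambda_1,\dots,\lambda_{n-2}$ ordered so that $\mu_1=\lambda_i$, and with $F(x)=f_{n-1}(x_{n-1})f_n(x_n)$. If $i\geq n-1$, put $f_1,\dots,f_{n-2}$ into the weight, and use the plane $\langle e_1,e_2\rangle$ and the vectors $\lambda_{n-1},\lambda_n$.\medskip

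\emph{Cases} (II) \emph{and} (III), $i\geq3$. Fix $t\in\TT$ and put $f_1,f_2$ into the weight. Use the plane $t^{-1}\Pi_1$ and the vectors $t^{-1}\lambda_3,\dots,t^{-1}\lambda_n$, with $\mu_1=t^{-1}\lambda_i$. We need $\lambda_i\notin\Pi_1$. Since $\lambda_i\in\Pi_1^{\perp}$, it would otherwise be a null vector in the good plane $\Pi_1$.\medskip

\emph{Cases} (II) \emph{and} (III) \emph{with $i=2$, and case} (II) \emph{with $i=1$.} For $j\geq3$ the coordinate $(t_1t_2x)_j$ does not depend on $t_1$. Write $t=t_1t_2$ and $t'=t_1't_2$. By Cauchy--Schwarz and \eqref{mass},
\[ |\NN|^2\ll\Delta\,\E_{t_1,t_1',t_2}\sum_{x\in V}\omega_0(x)\prod_{j=1}^2f_j((tx)_j)\overline{f_j((t'x)_j)}.\]
We have $\lambda_i\notin\Pi_1^{\perp}$. By Proposition \ref{rotations}(2), $\mu_1:=t^{-1}\lambda_i$ is parallel to $t'^{-1}\lambda_1$ or $t'^{-1}\lambda_2$ for only a proportion $O(2^{-K})$ of the triples. For these we use \eqref{mass}, and to the rest we apply Proposition \ref{free}, as follows.

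If $i=2$, put both copies of $f_1$ into the weight, and let $\Pi$ be a plane orthogonal to $t^{-1}\lambda_2$, $t'^{-1}\lambda_2$ and $t^{-1}e_2$. If $i=1$ and we are in case (II), the four vectors $t^{-1}\lambda_j$, $t'^{-1}\lambda_j$ $(j=1,2)$ and the vector $t^{-1}e_1$ all lie in $Z$, and we take a plane $\Pi\subset Z^{\perp}$. In both situations $\mu_1\notin\Pi$, because $B(\mu_1,t^{-1}e_i)=1$. Thus $|\NN|^2\ll2^{-K}\Delta^2$.\medskip

\emph{Case} (III), $i=1$. Now, in addition, $(t_1t_2x)_2$ does not depend on $t_2$, since $\lambda_2\in\Pi_2^{\perp}$. For fixed $x$, apply Cauchy--Schwarz in $t_2$ and then in $t_1$. H\"older's inequality in $x$ then gives
\[ |\NN|^4\ll\Delta^3\,\E_{t_1,t_1',t_2,t_2'}\sum_{x\in V}\omega_0(x)f_1((t_1t_2x)_1)\overline{f_1((t_1't_2x)_1)}\,\overline{f_1((t_1t_2'x)_1)}f_1((t_1't_2'x)_1).\]
The vector $t_1^{-1}\lambda_1-\lambda_1$ lies in $\Pi_1$ and so is fixed by $t_2$. Hence
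\[ (t_1t_2)^{-1}\lambda_1=t_1^{-1}\lambda_1+t_2^{-1}\lambda_1-\lambda_1.\]
The four linear forms therefore correspond to the vectors
\[ \mu,\quad\mu+h_1,\quad\mu+h_2,\quad\mu+h_1+h_2,\]
where $\mu=(t_1t_2)^{-1}\lambda_1$ and $h_j=t_j'^{-1}\lambda_1-t_j^{-1}\lambda_1\in\Pi_j$. Since $\lambda_1$ lies in neither $\Pi_1^{\perp}$ nor $\Pi_2^{\perp}$, Proposition \ref{rotations}(2) shows that $\mu$ is parallel to one of the other three vectors for only a proportion $O(2^{-K})$ of the quadruples. For these we use \eqref{mass}.

To apply Proposition \ref{free} to the others, we need a plane orthogonal to $W:=\langle\mu,h_1,h_2\rangle$ and not containing $\mu$. There is one unless $\dim W=3$ and $\mu\in W^{\perp}$. In that event $Q(\mu)=B(\mu,h_j)=0$. Since $Q(\mu+h_j)=Q(\lambda_1)=Q(\mu)$, we get $Q(h_j)=0$, and $B(h_1,h_2)=0$ in any case. So $Q$ would vanish on a three-dimensional subspace of $\Q^5$, which is impossible for a nonsingular form. Thus $|\NN|^4\ll2^{-K}\Delta^4$, and Proposition \ref{replacement} is proved.\qed

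\section{Solutions in the lattices}\label{sec-local}

It remains to prove Proposition \ref{local}. For a compact open set $E\subset\Z_p^n$, let
\[ \sigma_p(E):=\lim_{k\to\infty}p^k\vol\{x\in E:Q(x)\equiv N\pmod{p^k}\}.\]
The bound $O(r^{-n/2})$ for normalised Gauss sums modulo $r$ gives $\sigma_p(\Z_p^n)=1+O(p^{-3/2})$. We write $\sigma=\prod_p\sigma_p$, a measure on $\widehat\Z^n$. For a fixed box $\BB'$, any $q\geq1$ and any $b\in\Z^n$, we have
\begin{equation}\label{birch}
\#\{x\in V\cap X\BB':x\equiv b\pmod q\}=\sigma_{\infty}\,\sigma(b+q\widehat\Z^n)X^{n-2}+O(q^{O(1)}X^{n-2-c})
\end{equation}
for some $c>0$. Here $\sigma_{\infty}\ll1$ is the real density of $Q(x)=N/X^2$ in $\BB'$. If $\BB'=\BB$ then $\sigma_{\infty}\gg1$, by our assumption on $J$.

Formula \eqref{birch} is the classical circle method for $n\geq5$ integer variables, as in \cite{birch}. Only the dependence on $q$ needs comment. On the minor arcs one detects the congruence by additive characters. Weyl differencing removes linear phases, so the usual bound holds uniformly in $q$. On a major arc with denominator $r$ one splits into classes modulo $qr$, which costs $q^{O(1)}$ in the error term.

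We need some local estimates. Let $p_0$ be large in terms of $Q$, and write $G_p=(\Z_p^{\times})^n$.\medskip

\emph{Primes $p\leq p_0$.} Since $N$ is admissible there is a solution in $G_p$. At this solution the valuation of $\nabla Q$ is at most that of $\det(B(e_i,e_j))$. Hensel's lemma gives $\sigma_p(G_p)\gg1$.\medskip

\emph{Primes $p>p_0$.} Each nonzero solution modulo $p$ has $\sigma_p$-measure $p^{1-n}$. There are $p^{n-1}+O(p^{n-2})$ of these, and $O(p^{n-2})$ of them have a zero coordinate. So $\sigma_p(G_p)=1+O(1/p)$.

Moreover, the part of $G_p$ on which the $n$ Legendre symbols $(\frac{x_i}p)$ take prescribed values has measure $\gg1$. Indeed, the restriction of $Q$ to $x_i=0$ has rank at least $3$. So over $\overline\F_p$ the functions $x_i$ cut out distinct prime divisors on the quadric, and hence they are independent modulo squares in its function field. Thus $Q(c_1y_1^2,\dots,c_ny_n^2)=N$ is absolutely irreducible for all $c_i\in\F_p^{\times}$, and the Lang--Weil estimate \cite{lw} applies.\medskip

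\emph{Primes dividing $m$.} Suppose that $p^e\,\Vert\,m$, so that $p>K>p_0$, and let $v$ be as in Proposition \ref{rotations}(3). Put $E_p=t\Gamma\otimes\Z_p$. We claim that
\begin{equation}\label{local-m} \sigma_p(E_p)=p^{-e}(1+O(1/p)),\qquad\sigma_p(E_p\cap G_p)=p^{-e}(1+O(1/p)).\end{equation}
By Hensel's lemma, $v$ is congruent modulo $p^e$ to an isotropic vector $\tilde v\in\Z_p^n$. So there are coordinates $(y_1,y_2,u)$ over $\Z_p$ in which
\[ Q=y_1y_2+R(u),\qquad y_1=B(x,\tilde v),\qquad E_p=\{p^e\mid y_1\}.\]
Here $R$ is unimodular in $n-2\geq3$ variables. Put $\rho_j:=p^j\vol\{u:R(u)\equiv N\pmod{p^j}\}$. Then $\rho_1=1+O(1/p)$, and Gauss sums give $|\rho_j-\rho_{j-1}|\leq p^{-j/2}$. So $\rho_j=1+O(1/p)$ for all $j$.

Fix $y_1$ of valuation $j$. The set of $(y_2,u)$ with $Q\equiv N\pmod{p^k}$ then has volume $p^{-k}\rho_{\min(j,k)}$. Integrating over $y_1\in p^e\Z_p$ proves the first half of \eqref{local-m}.

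For the second half, there are $p^{n-2}(1+O(1/p))$ classes $(y_2,u)$ modulo $p$ with $u\not\equiv0$ and $R(u)\equiv N$. Each contributes $p^{2-n-e}$ to $\sigma_p(E_p)$. As $\lambda_i$ is not a multiple of $v$ modulo $p$, the coordinate $x_i$ restricts to a nonzero linear form in $(y_2,u)$ modulo $p$. Since $R-N$ is absolutely irreducible, this form vanishes on only $O(p^{n-3})$ of the classes. This proves \eqref{local-m}.

\begin{proof}[Proof of Proposition \ref{local}]
Note that $\prod_{p\leq H_A}(1+O(1/p))\leq\LL^{O(1)}$ and that $m\leq H_5$. So (1) follows from \eqref{birch} and \eqref{local-m}.

For (2), let $E\subset\widehat\Z^n$ be defined by the following conditions: $x\in E_p$ for $p\mid m$, $x\in G_p$ for $p\leq z$, and $\chi_i(x_i)\leq0$ for all $i$. Recall that the primes $p_i$ do not divide $m$. Once the components of $x$ at all other primes are fixed, the last condition can be ensured by prescribing Legendre symbols at the primes $p_i$. For instance, require $(\frac{x_i}{p_j})=1$ when $p_j\neq p_i$, and then choose $(\frac{x_i}{p_i})$ so that $\chi_i(x_i)=-1$. The local estimates therefore give
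\[ \sigma(E)\gg m^{-1}\LL^{-O(1)}.\]

Let $q$ be the product of $m$, the conductors and the primes up to $p_0$, so that $q=X^{o(1)}$. Consider the $x\in V\cap X\BB$ that satisfy the conditions at the primes dividing $q$. From these, sift out the $x$ for which $p\mid x_1\cdots x_n$ for some $p\leq z$ with $p\nmid q$. By \eqref{birch}, this sieve problem has level $X^{c'}$ for some $c'>0$. Its local densities $1-\sigma_p(G_p)/\sigma_p(\Z_p^n)$ are $O(1/p)$ and at most $\frac12$. Since $z=X^{o(1)}$, the fundamental lemma shows that $\gg\sigma(E)X^{n-2}$ points remain. This exceeds $X^{n-2}/(m\log X)$.
\end{proof}

\appendix

\section{Projecting the quadric along a plane}

Here we prove Lemma \ref{fibres}. We write $\lesssim$ for an inequality that holds up to a factor $H^{O(1)}$, which absorbs powers of $\log X$. Consider the points $x\in V$ with $|x|\leq2HX$. By Cauchy--Schwarz it suffices to show that, after $\lesssim X^{n-3}$ of them are discarded, there are $\lesssim X^{n-2}$ pairs $x,x'$ with $x-x'\in\Pi$.

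In what follows, all variables are integers of size at most $Y$, for some $Y=H^{O(1)}X$. The letters $a,b$ denote nonzero integers $\lesssim1$, and $c$ denotes an integer $\lesssim Y^2$. We set $\tau(0)=0$.

Let $\sq(d)$ be the largest integer whose square divides $d$. The congruence $ay^2\equiv c\pmod d$ has $\lesssim\tau(d)\sq(d)$ solutions, and
\begin{equation}\label{sq-sum} \sum_{d\leq Y}\tau(d)^{O(1)}\sq(d)/d\lesssim1.\end{equation}
We also use van der Corput's inequality $\tau(k)\ll\sum_{d\mid k,\ d\leq k^{1/3}}\tau(d)^{O(1)}$ (see \cite{landreau}). It gives
\begin{equation}\label{tau-sums}
\sum_y\tau(ay^2-c)\lesssim Y,\qquad\sum_y\tau(hy-c)\lesssim\tau(h)^{O(1)}Y\quad(0<|h|\leq Y).
\end{equation}
Counting ideals and units in $\Q(\sqrt{-ab})$, or factorising if $-ab$ is a square, gives
\begin{equation}\label{binary} \#\{(y_1,y_2):ay_1^2+by_2^2=c\}\lesssim\tau(c)+Y1_{c=0}.\end{equation}
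Together these imply the following.
\begin{itemize}
\item[$(\ast)$] A diagonal form in $k\geq3$ variables, with nonzero integer coefficients $\lesssim1$, takes each value $\lesssim Y^{k-2}$ times.
\end{itemize}
In particular, there are $\lesssim Y^{n-2}$ points $x$ in total.

There is an injective integer linear map $x\mapsto(y_1,y_2,u_1,\dots,u_{n-2})$, with entries $\lesssim1$, which takes $\Pi$ to $\{u=0\}$ and turns the equation $Q(x)=N$ into one of the three equations below. They correspond to $Q|_{\Pi}$ having rank $2$, $1$ or $0$. In each, $R$ is diagonal with nonzero integer coefficients $\lesssim1$. We must count pairs of solutions $(y,u)$, $(y',u)$.\medskip

\emph{Case 1: $ay_1^2+by_2^2+R(u_1,\dots,u_{n-2})=c$.} By $(\ast)$, there are $\lesssim Y^2$ pairs $y,y'$ with $ay_1^2+by_2^2=ay_1'^2+by_2'^2$. For each of them there are $\lesssim Y^{n-4}$ choices of $u$.\medskip

\emph{Case 2: $ay_1^2+u_1y_2+R(u_2,\dots,u_{n-2})=c$.} Discard the solutions with $u_1=0$. By $(\ast)$ there are $\lesssim Y^{n-3}$ of them. Each remaining pair satisfies
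\[ a(y_1^2-y_1'^2)=u_1(y_2'-y_2).\]
The pairs with $y_1'=\pm y_1$ have $y_2'=y_2$, and so number $\lesssim Y^{n-2}$. Otherwise choose $y_1,y_1'$, and then a divisor $u_1$ of the left side. By \eqref{binary} and \eqref{tau-sums} there are $\lesssim\tau(u_1)^{O(1)}Y^{n-4}$ choices of $(y_2,u_2,\dots,u_{n-2})$, and these determine $y_2'$. The total is
\[ \lesssim Y^{n-4}\sum_{y_1'\neq\pm y_1}\tau(y_1-y_1')^{O(1)}\tau(y_1+y_1')^{O(1)}\lesssim Y^{n-2}.\]

\emph{Case 3: $u_1y_1+u_2y_2+R(u_3,\dots,u_{n-2})=c$.} Discard the $O(Y^{n-3})$ solutions with $u_1=u_2=0$. Otherwise write $(u_1,u_2)=dh$ with $h\in\Z^2$ primitive. Given $u$, there are $O(Y/|h|)$ choices for $y$. There are none unless $R\equiv c\pmod d$, which holds for $\lesssim Y^{n-4}\tau(d)\sq(d)/d$ choices of $(u_3,\dots,u_{n-2})$. By \eqref{sq-sum}, the number of pairs is
\[ \lesssim Y^{n-2}\sum_{0<|h|\leq Y}|h|^{-2}\sum_{d\leq Y}\tau(d)\sq(d)/d\lesssim Y^{n-2}.\]
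This proves Lemma \ref{fibres}.\qed

\section{A generalised von Neumann inequality}

Lemma \ref{neumann} is a standard type of estimate (compare \cite[Appendix C]{gt}). We include a proof because we need the dependence on $R$ to be polynomial.

By adding copies of $\ell_2$ carrying the constant function $1$ on $\Q$, we may assume that $k=2n$. For $2\leq i\leq2n$ choose $h_i\in\Gamma'$ with $\ell_i(h_i)=0$ and $\ell_1(h_i)=b$, where $b$ is a positive integer independent of $i$. We can arrange that $b,|h_i|\leq R^C$, with $C=O(1)$. Put $L=\lfloor\eps X/R^C\rfloor$. Shifting $x$ by $\sum_il_ih_i$, where $l_i\in[L]$, changes the average over $\CC$ by $O(\eps)$. So it is enough to bound, for fixed $x$, an expression
\[ \E_{l_2,\dots,l_{2n}\in[L]}\ g_1\big(\ell_1(x)+b(l_2+\dots+l_{2n})\big)\prod_{i=2}^{2n}G_i(l),\]
in which $G_i$ is $1$-bounded and independent of $l_i$.

This vanishes unless $\ell_1(x)$ is an integer of size $O(X)$. We may therefore work in $\Z/p\Z$, for a prime $p\asymp X$ large enough to avoid wraparound. Absorb each condition $l_i\in[L]$ into some $G_j$ with $j\neq i$. Since $b$ is invertible modulo $p$, applying Cauchy--Schwarz once in each of the $2n-1$ variables bounds the expression by
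\[ (p/L)^{2n-1}\Vert g_1\Vert_{U^{2n-1}(\Z/p\Z)}\ll R^{O(1)}\eps^{1-2n}\Vert g_1\Vert_{U^{2n-1}[X]}\leq R^{O(1)}\eps.\]
This proves Lemma \ref{neumann}.\qed

\end{document}
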